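\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{example}[lemma]{Example}
\newtheorem{tab}[lemma]{Table}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ad}{\mathbb{A}_k}
\newcommand{\claim}[1]{\medskip\noindent\textit{Claim #1:}}

\title{The closure of the rational points on\\ Del Pezzo surfaces and conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Mazur conjectured that if the rational points of a smooth variety over $\bQ$ are Zariski dense,
then their real closure is a union of connected components of the real locus.
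We prove this for Del Pezzo surfaces of degree 2 and for conic bundles with at most 7 singular fibres.
It follows for every geometrically rational surface with $K^2\geq1$,
except for Del Pezzo surfaces of degree 1 and Picard rank 1.

More generally, we show that on such a surface over any number field the closure of the
rational points is open in the space of adelic points.
The proof uses families of birational maps which move every point of the surface in every direction.

As applications we obtain weak weak approximation for all these surfaces, and
Mazur's conjecture on fibres of positive rank for all rational elliptic surfaces with a reducible fibre.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$.
Its \textit{adelic space} is the compact space
\[
X(\Ad)=\prod_v X(k_v),
\]
where $v$ runs over all places of $k$.
We write $Z(X)$ for the closure of $X(k)$ in $X(\Ad)$.
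We call a surface \textit{rational} if it becomes birational to the plane over $\bC$.
Such a surface need not have a parametrization over $k$, and $Z(X)$ may be a nonempty proper subset of $X(\Ad)$.

Our starting point is the following case of a conjecture of Mazur \cite{maz}.

\textbf{Problem 1.}
\textit{Let $X$ be a rational surface over $\bQ$ with Zariski dense rational points.
Show that the closure of $X(\bQ)$ in $X(\bR)$ is a union of connected components.}

Mazur stated the conjecture for all smooth varieties, and in that generality it is false \cite{css}.
For rational surfaces it is expected to hold.
It is known for Del Pezzo surfaces of degree at least 4 and for conic bundles with at most 5 singular
fibres (see \cite{ss}), and for cubic surfaces by work of Swinnerton-Dyer (see \cite{maz} and \cite{sd}).
It is also known for some special conic bundles with more singular fibres,
for instance when these fibres all lie over rational points \cite{bms}.
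To our knowledge the next cases have remained open: Del Pezzo surfaces of degree 2,
and conic bundles with 6 or 7 singular fibres.

We settle these cases. Let us call $X$ \textit{admissible} if it has a birational morphism over $k$ onto
\begin{itemize}
\item a Del Pezzo surface of degree at least 2, or
\item a conic bundle over $\bP^1$ with at most 7 singular geometric fibres.
\end{itemize}
Theorem~\ref{thm:mazur} solves problem 1 for all admissible surfaces, with no assumption of generality.

For example, consider the Del Pezzo surface of degree 2 given by
\[
w^2=z^4-2(x^2-z^2)^2-2(y^2-z^2)^2.
\]
Its real locus consists of 4 spheres.
Each of them contains a point with $x=\pm1$, $y=\pm1$ and $z=w=1$.
We will see in Example~\ref{exm:spheres} that these 4 points are enough to conclude
that every real point is a limit of rational points.

We deduce our solution from a statement about all places at once.

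\textbf{Problem 2.}
\textit{Let $X$ be a rational surface over a number field. Show that $Z(X)$ is open in $X(\Ad)$.}

This is predicted by the conjecture of Colliot-Th\'el\`ene and Sansuc \cite{cs} that $Z(X)$ is the Brauer--Manin set.
Our main result, Theorem~\ref{thm:main}, solves problem 2 for admissible surfaces with Zariski dense rational points.
We do not identify $Z(X)$ with the Brauer--Manin set.

A variety has \textit{weak weak approximation} if its rational points are dense in $\prod_{v\notin S}X(k_v)$ for some finite set $S$.
Colliot-Th\'el\`ene conjectured this for smooth unirational varieties (see section 3.5 in \cite{ser2}).

\textbf{Problem 3.}
\textit{Show that unirational surfaces over number fields have weak weak approximation.}

The work closest to ours concerns this problem.
It was solved for cubic surfaces in \cite{sd},
for general Del Pezzo surfaces of degree 1 or 2 with a conic fibration in \cite{ds},
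and for Del Pezzo surfaces of degree 2 with a sufficiently general rational point in \cite{dsw}.
Weak weak approximation says nothing about the places in $S$, and thus nothing about problem 1.
Theorem~\ref{thm:mazur} recovers these results and extends them to all conic bundles with at most 7 singular fibres.

A second conjecture in \cite{maz} concerns families of elliptic curves.

\textbf{Problem 4.}
\textit{Let $E_t$ be a family of elliptic curves over $\bQ$, with parameter $t$ on the line.
Show that the set of $t\in\bQ$ such that $E_t$ has positive rank is either finite or dense in $\bR$.}

Special families were treated for instance in \cite{roh} and \cite{mun}.
Theorem~\ref{thm:rank} solves this problem for every rational elliptic surface with a reducible fibre.

Our method is to find birational self-maps of $X$, depending on a point of an affine space,
which move any given point in any given direction.
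Theorem~\ref{thm:criterion} shows that the existence of such maps forces $Z(X)$ to be open.
The geometric work is to construct them at \textit{every} point,
including the points of the ramification curve and the singular points of fibres.

Two classes of minimal rational surfaces are not admissible:
Del Pezzo surfaces of degree 1 and Picard rank 1, and minimal conic bundles with at least 8 singular fibres.
We prove nothing about them. They are birationally rigid \cite{isk2}, so the maps that we use are not available.
Table~\ref{tab:summary} gives an overview.

\section{Moving families}

Throughout, $k$ is a number field with a fixed embedding into $\bC$.
Varieties are geometrically integral.
Varieties and maps are defined over $k$ unless we say otherwise.
A birational map is a \textit{local isomorphism} at a point if it restricts to an open immersion
on a Zariski neighbourhood of this point.

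Let $X$ be a smooth variety. Consider a birational map of the form
\[
g: X\times\bA^n\dashrightarrow X\times\bA^n,\qquad (x,w)\mapsto(g_w(x),w),
\]
and let $\Omega_g$ be the open set on which it is a local isomorphism.
We call $g$ a \textit{moving family} if $\Omega_g$ meets $X\times\{0\}$ and $g_0$ is the identity.
This is a birational version of the sprays of Gromov \cite{gro}.

We call $g$ \textit{active} at $x\in X(\bC)$ if $(x,0)\in\Omega_g$.
In this case the \textit{velocity} of $g$ at $x$ is the image of the differential of $w\mapsto g_w(x)$ at $w=0$.
It is a subspace of the tangent space $T_xX$.
The points where $g$ is active with velocity $T_xX$ form an open subset $U_g\subset X$, which is defined over $k$.

Let $M_x\subset T_xX$ be the sum of the velocities of all moving families that are active at $x$.
We call $X$ \textit{mobile at $x$} if $M_x=T_xX$, and \textit{mobile} if this holds for all $x\in X(\bC)$.
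Note that $x$ is an arbitrary complex point, whereas the families are defined over $k$.

\begin{proposition}
\label{prp:moving}
\textbf{(properties of moving families)}

Let $g$ and $g'$ be moving families on $X$ that are active at $x$.
\begin{itemize}
\item[\textbf{a)}] The inverse of $g$ is a moving family. It is active at $x$ with the same velocity as $g$.
\item[\textbf{b)}] The maps $g_w\circ g'_{w'}$ form a moving family with parameter $(w,w')$.
It is active at $x$, and its velocity is the sum of the velocities of $g$ and $g'$.
\item[\textbf{c)}] If a birational map $f:X\dashrightarrow X'$ is a local isomorphism at $x$,
then its differential sends $M_x$ onto $M_{f(x)}$.
\item[\textbf{d)}] If $X$ is mobile, then it is covered by finitely many sets $U_{g^1},\ldots,U_{g^m}$.
\end{itemize}
\end{proposition}

\begin{proof}
Assertions a) and b) follow from the chain rule, since $g_0$ and $g'_0$ are the identity.
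For c) we pass from $g_w$ to $f\circ g_w\circ f^{-1}$.
If $X$ is mobile, then by b) each point lies in some $U_g$, and d) follows by quasi-compactness.
\end{proof}

\section{Local classes}

In this section $X$ is a smooth projective mobile variety with a rational point $x_0$.
We fix $g^1,\ldots,g^m$ as in Proposition~\ref{prp:moving}.d) and write $U_j=U_{g^j}$.
We may assume that $x_0\in U_1$.

Let $v$ be a place of $k$.
A \textit{move} at $v$ replaces a point $x\in X(k_v)$ by $g_w(x)$,
where $g$ is a moving family and $(x,w)\in\Omega_g(k_v)$.
A move is undone by a move along the inverse family.
Thus being connected by a chain of moves is an equivalence relation on $X(k_v)$.
We call its classes the \textit{local classes} at $v$.

In order to count the local classes we need a parametrization with irreducible fibres.
Let $T$ be the open set of parameters $u$ such that $(x_0,u)\in\Omega_{g^1}$. The morphism
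\[
\rho:T\to X,\qquad u\mapsto g^1_u(x_0),
\]
is dominant. In particular $X$ is unirational.
Let $h$ be the composite of $g^1,\ldots,g^m$, with parameter $w=(w_1,\ldots,w_m)$.
Let $T^+$ be the open set of pairs $(u,w)$ such that $u\in T$ and $(\rho(u),w)\in\Omega_h$. We obtain a dominant morphism
\[
\psi:T^+\to X,\qquad (u,w)\mapsto h_w(\rho(u)).
\]
The idea that composing parametrizations makes their fibres irreducible occurs in \cite{kol1},
and it is applied to approximation in \cite{ds} and \cite{dsw}. In our setting it has a short proof.

\begin{proposition}
\label{prp:irreducible}
\textbf{(a parametrization with irreducible fibres)}

The generic fibre of $\psi$ is geometrically irreducible.
\end{proposition}

\begin{proof}
We work over $\bC$.
Let $\mu:X'\to X$ be the normalization of $X$ in the algebraic closure of $\rho^*\bC(X)$ in $\bC(T)$.
Let $B\subsetneq X$ be a closed set outside of which $\mu$ is \'etale.
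Let $\nu:X''\to X$ be the normalization of $X$ in the algebraic closure of $\psi^*\bC(X)$ in $\bC(T^+)$.
Since $T^+$ is normal, $\psi=\nu\circ\psi''$ for a morphism $\psi'':T^+\to X''$.
We have to show that $\nu$ is an isomorphism.

Let $x\in X(\bC)$ and choose $j$ such that $x\in U_j$.
The inverse of $g^j$ has velocity $T_xX$ at $x$, so it carries $x$ to a Zariski dense set of points.
Hence there is a pair $(x^*,w_j^*)\in\Omega_{g^j}$ with $x^*\notin B$ such that
the birational map $\gamma=g^j_{w^*_j}$ sends $x^*$ to $x$.
Note that $\gamma$ is a local isomorphism at $x^*$.

\claim{1} There is a dominant rational map $\theta:X'\dashrightarrow X''$ such that $\nu\circ\theta=\gamma\circ\mu$.

Let $w^*=(0,\ldots,w_j^*,\ldots,0)$.
For general $u\in T$ we have $(u,w^*)\in T^+$ and $\psi(u,w^*)=\gamma(\rho(u))$.
Thus $u\mapsto\psi''(u,w^*)$ is a rational map $T\dashrightarrow X''$ which lifts $\gamma\circ\rho$.
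It is dominant, because $\gamma\circ\rho$ is dominant and $\nu$ is finite.
It embeds $\bC(X'')$ into $\bC(T)$ as an algebraic extension of $\rho^*\gamma^*\bC(X)=\rho^*\bC(X)$.
The image is therefore contained in $\bC(X')$.

\claim{2} The cover $\nu$ is \'etale over $x$.

We use $\gamma$ to identify a neighbourhood of $x$ with a neighbourhood of $x^*$ that is disjoint from $B$.
By claim 1, over this neighbourhood $X''$ is the normalization in an intermediate field of a finite \'etale cover.
Such a normalization is \'etale.

Since $x$ was arbitrary, $\nu$ is finite \'etale.
A smooth projective unirational complex variety is simply connected \cite{ser1}, and so $\nu$ is an isomorphism.
\end{proof}

\begin{proposition}
\label{prp:classes}
\textbf{(properties of local classes)}
\begin{itemize}
\item[\textbf{a)}] At each place the local classes are open and finite in number.
\item[\textbf{b)}] At all but finitely many places there is only 1 local class.
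\end{itemize}
\end{proposition}

\begin{proof}
A point $x\in X(k_v)$ lies in some $U_j$.
By the implicit function theorem the points $g^j_w(x)$, with $w$ close to $0$, fill a neighbourhood of $x$.
Thus the classes are open, and a) follows from the compactness of $X(k_v)$.

For b) we use a standard consequence of the Lang--Weil estimates \cite{lw} and Hensel's lemma.
Suppose that a morphism of $k$-varieties is smooth and surjective with geometrically irreducible fibres.
Then any model of it over $\cO_k[1/N]$ is surjective on $\cO_v$-points for almost all $v$.

By Proposition~\ref{prp:irreducible} and generic smoothness, there is a dense open set $V\subset X$
such that $\psi^{-1}(V)\to V$ is a morphism of this kind. Let
\[
W_j=\{~(x,w)\in\Omega_{g^j}~|~x\in U_j \textrm{ and } g^j_w(x)\in V~\}.
\]
The fibres of the projection $W_j\to U_j$ are nonempty open subsets of an affine space.
So this projection is of the same kind.

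We choose $N$ and models over $\cO_k[1/N]$ of all these varieties and maps, including the maps $W_j\to V$ given by $g^j$.
We may assume that the model of $X$ is proper and is covered by the models of the $U_j$.
Let $x\in X(k_v)=X(\cO_v)$. Then $x\in U_j(\cO_v)$ for some $j$.
If $v$ lies outside a finite set, which does not depend on $x$, then $x$ lifts to $W_j(\cO_v)$.
Hence a move carries $x$ to a point of $V(\cO_v)$.
This point is of the form $\psi(u,w)$ with $(u,w)\in T^+(k_v)$, and so it is reached from $x_0$ in 2 moves.
\end{proof}

A \textit{box} is a product $\prod_v C_v\subset X(\Ad)$, where $C_v$ is a local class at $v$.
By Proposition~\ref{prp:classes} the boxes partition $X(\Ad)$ into finitely many open sets.

\begin{theorem}
\label{thm:criterion}
\textbf{(rational points on mobile varieties)}

Let $X$ be a smooth projective mobile variety with a rational point.

Then $Z(X)$ is a union of boxes. In particular it is open in $X(\Ad)$.
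\end{theorem}

\begin{proof}
~

\claim{1} If $U\subset X$ is open and dense, then $U(k)$ is dense in $Z(X)$.

Let $x\in X(k)$ and choose $j$ with $x\in U_j$.
The parameters $w$ such that $(x,w)\in\Omega_{g^j}$ and $g^j_w(x)\in U$ form a dense open subset of an affine space.
By weak approximation this subset has rational points that are arbitrarily close to $0$ at any finite set of places.
Thus $x$ is a limit of points of $U(k)$.

\claim{2} If $x=(x_v)\in Z(X)$, and $x'$ is obtained from $x$ by a move at a single place $v_0$, then $x'\in Z(X)$.

Write $x'_{v_0}=g_w(x_{v_0})$.
Let $S$ be a finite set of places containing $v_0$, and let $N_v$ be an open neighbourhood of $x'_v$ for each $v\in S$.
Let $U$ be the dense open set where $g$ is active.
By claim 1 there is a point $a\in U(k)$ so close to $x$ that
\[
(a,w)\in\Omega_g(k_{v_0}),\qquad g_w(a)\in N_{v_0},\qquad a\in N_v \textrm{ for all } v\in S\setminus\{v_0\}.
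\]
We choose a rational parameter $b$ that is close to $w$ at $v_0$ and close to $0$ at the other places of $S$.
The map $g$ is continuous at $(a,w)$ and at $(a,0)$, and $g_0(a)=a$.
Hence the rational point $g_b(a)$ is defined and lies in $N_v$ for all $v\in S$.

\claim{3} A box that meets $Z(X)$ is contained in $Z(X)$.

By claim 2 we can change finitely many coordinates of a point of $Z(X)$ within their local classes without leaving $Z(X)$.
The points obtained in this way are dense in the box, and $Z(X)$ is closed.
\end{proof}

\section{Del Pezzo surfaces}

A \textit{quartic double space} is a double cover $\varphi:X\to\bP^d$, with $d\geq2$,
that is branched along a smooth quartic hypersurface.
For $d=2$ these are exactly the Del Pezzo surfaces of degree 2.
We allow any $d$, since the proof is the same.

We need the following result of Salgado, Testa and V\'arilly-Alvarado \cite{stv}, which refines a theorem of Manin \cite{man}.
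A Del Pezzo surface of degree 2 is unirational over its ground field if it has a rational point
that lies neither on the ramification curve nor on 4 exceptional curves.

Our moving families are products of 2 reflections on curves of genus 1.
For $d=2$ these reflections are the classical Bertini involutions.
They play the role that the chord construction plays on cubic surfaces in \cite{man} and \cite{sd}.

\begin{proposition}
\label{prp:dp}
\textbf{(mobility of Del Pezzo surfaces)}

Let $X$ be a quartic double space or a Del Pezzo surface of degree at least 2.
Suppose that $X(k)$ is Zariski dense.

Then $X$ is mobile.
\end{proposition}

\begin{proof}
In claims 1 to 4 we assume that $X$ is a quartic double space.

\claim{1} There is a dominant rational map $p:\bA^n\dashrightarrow X$.

Let $P\in X(k)$ be a general point.
The generic plane through $\varphi(P)$ is defined over a purely transcendental extension $L$ of $k$.
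Its preimage is a Del Pezzo surface of degree 2 over $L$.
The point $P$ lies neither on the ramification curve nor on an exceptional curve of this surface.
By \cite{stv} the surface is unirational over $L$, and it dominates $X$.

\medskip
Let $\Omega\subset X\times X$ be the open set of pairs $(x,y)$ such that $\varphi(x)\neq\varphi(y)$
and the line through these 2 points is transversal to the quartic.
The preimage $C_{xy}$ of this line is a smooth curve of genus 1.
Let $s(x,y)$ be the unique point of $C_{xy}$ such that
\[
s(x,y)+x\sim 2y.
\]
This is the inverse of $x$ in a family of elliptic curves with origin $y$, so $s:\Omega\to X$ is a morphism.
Let $\Omega'\subset\Omega$ be the open subset where $\varphi(s(x,y))\neq\varphi(y)$.

\claim{2} The map $(x,y)\mapsto(s(x,y),y)$ is an involution of $\Omega'$.

If $z=s(x,y)$, then $C_{zy}=C_{xy}$ and therefore $s(z,y)=x$.

\claim{3} For every $x\in X(\bC)$ the open set $\{y~|~(x,y)\in\Omega'\}$ is nonempty, and the map $y\mapsto s(x,y)$ is dominant.

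The quartic is smooth, and its projection from $\varphi(x)$ is generically \'etale.
Hence a general line through $\varphi(x)$ is transversal to the quartic, also when $\varphi(x)$ lies on the quartic.
Let $C$ be the preimage of such a line, and let $H$ be the class of a fibre of $\varphi|_C$.
With $x$ as origin, the map $y\mapsto s(x,y)$ is multiplication by 2 on $C$.
The equality $\varphi(s(x,y))=\varphi(y)$ means that $y=x$ or $3y\sim x+H$, and this excludes only finitely many $y\in C$.
The claim follows, as the curves $C$ sweep out a dense subset of $X$.

\claim{4} The variety $X$ is mobile at every $x\in X(\bC)$.

By claims 1 and 3 and generic smoothness, we can choose $w_0\in k^n$ such that $y_0=p(w_0)$ is defined,
$(x,y_0)\in\Omega'$, and $w\mapsto s(x,p(w))$ has surjective differential at $w_0$. We set
\[
g_w(z)=s\bigl(s(z,p(w_0+w)),\,y_0\bigr).
\]
By claim 2 this is a moving family that is active at $x$.
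The map $s(\cdot,y_0)$ is a local isomorphism at $s(x,y_0)$, so the velocity of $g$ at $x$ is $T_xX$.

\claim{5} A Del Pezzo surface $X$ of degree at least 3 with Zariski dense rational points is mobile.

Let $x\in X(\bC)$. We blow up $K_X^2-2$ general rational points different from $x$.
The result is a Del Pezzo surface of degree 2, and we apply claim 4 and Proposition~\ref{prp:moving}.c).
\end{proof}

\section{Conic bundles}

A \textit{conic bundle} is a smooth projective surface $X$ with a morphism $\pi:X\to\bP^1$
such that each geometric fibre is either a smooth rational curve or a pair of $(-1)$-curves meeting transversally in 1 point.
We call such an intersection point a \textit{node}.
Let $\Sigma\subset\bP^1(\bC)$ be the set of points with a singular fibre.
Then $K_X^2=8-\#\Sigma$.
We use the letter $\pi$ for the projection of any conic bundle.

\begin{proposition}
\label{prp:vertical}
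\textbf{(moving along fibres)}

Let $X$ be a conic bundle, and let $x\in X(\bC)$ lie on a smooth fibre.

Then $M_x$ contains the tangent line of this fibre.
\end{proposition}

\begin{proof}
Over a small open subset of $\bP^1_k$ that contains $\pi(x)$, the surface $X$ is a family of plane conics,
given by an invertible symmetric matrix $Q$ of regular functions.
Let $W$ be the skew-symmetric $3\times3$ matrix with entries $w_1,w_2,w_3$.
The Cayley transform $(Q-W)^{-1}(Q+W)$ preserves $Q$, and it defines a moving family that is active at $x$.
Its derivative at $w=0$ is $W\mapsto 2Q^{-1}W$, which maps onto the Lie algebra of $\mathrm{SO}(Q)$.
This group acts transitively on the conic.
\end{proof}

A second direction will come from Del Pezzo surfaces of degree 1.
We use the following classical facts (see chapter 8 in \cite{dol}).
\begin{itemize}
\item The blow up of a Del Pezzo surface of degree at least 3, in a point that lies on no $(-1)$-curve, is a Del Pezzo surface.
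The same holds in degree 2 if the point also avoids the ramification curve, which has genus 3.
\item The covering involution $\iota$ of a Del Pezzo surface of degree 2 acts on divisor classes by $\iota(D)=(DK)K-D$.
\item A Del Pezzo surface of degree 1 has a canonical automorphism, the Bertini involution $\sigma$.
It is defined over the ground field, it preserves each member of $|-K|$, and it acts on divisor classes by $\sigma(D)=2(DK)K-D$.
\end{itemize}

An \textit{elementary transformation} of a conic bundle blows up a point on a smooth fibre and contracts the strict transform of this fibre.
It does not change $\Sigma$.
Koll\'ar and Mella \cite{km} varied a conic bundle with $K^2=1$ by elementary transformations in their proof of its unirationality.
We use the same device to put a prescribed point in good position with respect to a Bertini involution.

Let $X'$ be a conic bundle that is also a Del Pezzo surface of degree 1.
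We call a point $x'\in X'(\bC)$ \textit{good} in each of the following 2 cases:
\begin{itemize}
\item $x'$ is not a node, $\sigma(x')$ lies on a smooth fibre,
and the restriction of $\pi\circ\sigma$ to the fibre through $x'$ is unramified at $x'$;
\item $x'$ is a node and $\sigma(x')$ is not a node.
\end{itemize}

\begin{proposition}
\label{prp:model}
\textbf{(good models)}

Let $X$ be a conic bundle with $\#\Sigma=7$ such that $X(k)$ is Zariski dense.
Let $x\in X(\bC)$.

Then there is a conic bundle $X'$ over $k$, which is a Del Pezzo surface of degree 1,
and a birational map $X\dashrightarrow X'$ over $\bP^1_k$, which is an isomorphism near the fibre through $x$ and sends $x$ to a good point.
\end{proposition}

\begin{proof}
We first construct such a model over $\bC$, and then we deform it to a model over $k$.
Let $t_0=\pi(x)$ and $\Sigma=\{t_1,\ldots,t_7\}$. If $t_0\in\Sigma$, then we number the points so that $t_7=t_0$.

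We start with the plane blown up in 1 point, with its ruling over $\bP^1$.
We successively blow up a general point of the fibre over $t_1,\ldots,t_7$.
At each step this fibre is a smooth rational curve with self-intersection 0.
So it is neither a $(-1)$-curve nor a ramification curve of genus 3.
Hence we obtain a complex conic bundle $X'$, with singular fibres over $\Sigma$, that is a Del Pezzo surface of degree 1.

\claim{1} A general point on any component $C$ of any fibre of $X'$ is good.

If $F$ is the class of a fibre, then $FK=-2$ and $FC=0$. Thus $F\sigma(C)=-4\,CK>0$.
So $\pi\circ\sigma$ is not constant on $C$, and the claim follows.

\claim{2} The node $x'$ of $X'$ over $t_7$ is good.

Let $Y$ be the Del Pezzo surface of degree 2 that precedes the last blow up, with double cover $\varphi:Y\to\bP^2$.
Let $\ell\subset Y$ be the fibre over $t_7$, and let $q\in\ell$ be the general point that is blown up.
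Let $E\subset X'$ be the exceptional curve and let $\ell'$ be the strict transform of $\ell$.
Then $x'=E\cap\ell'$ is the tangent direction of $\ell$ at $q$.

The fibres of $\pi\circ\iota$ form the pencil $|-2K_Y-\ell|$, and $(-2K_Y-\ell)\ell=4$.
Since $q$ is general, the member through $q$ is transversal to $\ell$ at $q$.
The irreducible curve $\sigma(\ell')$ has class $(-2K_Y-\ell)-E$, so it is the strict transform of this member.
It follows that $x'\notin\sigma(\ell')$, and thus $\sigma(x')\neq x'$.

It remains to exclude the 6 nodes that come from $Y$.
The curve $\ell$ has anticanonical degree 2.
Its image $\varphi(\ell)$ is not a line, since otherwise $\ell\in|-K_Y|$, whereas $\ell^2=0$.
So $\varphi$ maps $\ell$ isomorphically onto a smooth conic.
Let $A'\in|-K_{X'}|$ be a curve through $x'$. It also passes through $\sigma(x')$.
Its image in $Y$ is the preimage of a line $\Lambda$, and it meets $\ell$ at $q$ with multiplicity at least 2.
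Hence $\Lambda$ is the tangent line of the conic at $\varphi(q)$.
A point of the plane lies on at most 2 tangent lines of a smooth conic.
Since $q$ is general, $\Lambda$ contains the image of none of the 6 nodes of $Y$. This proves the claim.

\medskip
By claims 1 and 2 we can choose a good point $x'\in X'$ over $t_0$, which is a node if and only if $x$ is a node.

\claim{3} There is a sequence of complex elementary transformations, centred on fibres outside $\Sigma\cup\{t_0\}$,
that transforms $(X,x)$ into $(X',x')$.

In each singular fibre of $X$ and of $X'$ we contract 1 component.
If $x$ and $x'$ are not nodes, then we do not contract the components that contain them.
We obtain 2 $\bP^1$-bundles, each with a marked point over every point of $\Sigma$.
We trivialize both over an affine line that contains $\Sigma\cup\{t_0\}$.

For each $t\in\Sigma\cup\{t_0\}$ we choose a matrix in $\mathrm{GL}_2(\bC)$.
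If $t\in\Sigma$, then we require that it sends the marked point to the marked point.
If $t=t_0$ and $x$ is not a node, then we also require that it sends $x$ to $x'$.
This is possible because $\mathrm{GL}_2(\bC)$ is doubly transitive on $\bP^1$.
We interpolate these matrices by a matrix of polynomials.
It defines a birational map $X\dashrightarrow X'$ over $\bP^1$, which is an isomorphism
over a neighbourhood of $\Sigma\cup\{t_0\}$ and sends $x$ to $x'$.
Near the remaining fibres both surfaces are $\bP^1$-bundles.
By the elementary divisor theorem the map is a composite of elementary transformations centred on these fibres.

\claim{4} The model can be chosen over $k$.

Let $n$ be the length of the sequence in claim 3.
We construct a complex variety $T_n$ that parametrizes all sequences of $n$ elementary transformations of $X$
centred on fibres outside $\Sigma\cup\{t_0\}$, together with the family $\mathcal{X}_n\to T_n$ of resulting surfaces.
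Let $T_0$ be a point and let $\mathcal{X}_0=X$.
Let $T_{i+1}\subset\mathcal{X}_i$ be the open set of points that do not lie over $\Sigma\cup\{t_0\}$.
Let $\mathcal{X}_{i+1}$ be the elementary transform of $\mathcal{X}_i\times_{T_i}T_{i+1}$ along the diagonal section.
This makes sense in families: away from $\Sigma$ we have the projectivization of a rank 2 vector bundle,
and we replace this bundle by the kernel of a surjection onto a line bundle on a Cartier divisor.

The morphisms $T_{i+1}\to T_i$ are smooth with irreducible fibres, so $T_n$ is irreducible.
The family $\mathcal{X}_n\to T_n$ is smooth and proper, and $x$ defines a section of it.
The locus in $T_n$ where $-K$ is ample is open.
Over this locus the family is locally a weighted sextic $w^2=f$, and the Bertini involutions are given by $w\mapsto-w$.
It follows that the locus where in addition $x$ is good is open. By claim 3 it is not empty.

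The sequences whose centres lie on distinct fibres form a dense open subset of $T_n$, which is also an open subset of $X^n$.
Since $X(k)$ is Zariski dense, the good locus contains such a sequence with all centres in $X(k)$.
The corresponding surface and birational map are defined over $k$.
\end{proof}

\begin{proposition}
\label{prp:cb}
\textbf{(mobility of conic bundles)}

Let $X$ be a conic bundle with $\#\Sigma\leq7$ such that $X(k)$ is Zariski dense.

Then $X$ is mobile.
\end{proposition}

\begin{proof}
Let $x\in X(\bC)$.
We blow up $7-\#\Sigma$ rational points on distinct smooth fibres that do not contain $x$.
By Proposition~\ref{prp:moving}.c) we may thus assume that $\#\Sigma=7$.

Let $X'$ be a model as in Proposition~\ref{prp:model}, and let $x'$ be the image of $x$.
By Proposition~\ref{prp:moving}.c) it suffices to show that $X'$ is mobile at $x'$ or at $\sigma(x')$.
Note that $X'$ is again a conic bundle with 7 singular fibres and Zariski dense rational points.
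So each of the following claims, once it is proved, applies to $X'$ as well.

\claim{1} If $x$ lies on a smooth fibre, then $X$ is mobile at $x$.

Both $x'$ and $\sigma(x')$ lie on smooth fibres.
We apply Proposition~\ref{prp:vertical} at both points, and transport the second tangent line by $\sigma$.
We find that $M_{x'}$ contains the kernels of the differentials of $\pi$ and of $\pi\circ\sigma$.
These 2 lines are distinct because $x'$ is good.

\claim{2} If $x$ is not a node, then $X$ is mobile at $x$.

The point $\sigma(x')$ lies on a smooth fibre, so $X'$ is mobile there by claim 1.

\claim{3} If $x$ is a node, then $X$ is mobile at $x$.

The point $\sigma(x')$ is not a node, so $X'$ is mobile there by claim 2.
\end{proof}

\section{The closure of the rational points on rational surfaces}

We now pass from Del Pezzo surfaces and conic bundles to the surfaces that lie above them.

\begin{proposition}
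\label{prp:blowup}
\textbf{(closure along birational morphisms)}

Let $f:X\to Y$ be a birational morphism of smooth projective varieties.
Suppose that $Z(Y)$ is open.

Then $Z(X)=f^{-1}(Z(Y))$. In particular $Z(X)$ is open.
\end{proposition}

\begin{proof}
The inclusion $Z(X)\subset f^{-1}(Z(Y))$ holds by continuity.
Conversely, let $x\in f^{-1}(Z(Y))$.
Let $S$ be a nonempty finite set of places, and let $N_v$ be an open neighbourhood of $x_v$ for $v\in S$.
Since $Z(Y)$ is open, we can enlarge $S$ and shrink the $N_v$ such that
\[
\prod_{v\in S}f(N_v)\times\prod_{v\notin S}Y(k_v)\subset Z(Y).
\]
Let $U\subset X$ be a dense open set on which $f$ is an open immersion.
As $X$ is smooth, the open sets $f(N_v\cap U(k_v))$ are not empty.
So there is a rational point of $Y$ that lies in all of them.
It lifts to a point of $U(k)$ that lies in $N_v$ for all $v\in S$.
\end{proof}

\begin{theorem}
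\label{thm:main}
\textbf{(closure of the rational points)}

Let $X$ be a smooth projective rational surface over a number field $k$, such that $X(k)$ is Zariski dense.
\begin{itemize}
\item[\textbf{a)}] If $X$ is admissible, then the closure of $X(k)$ in $X(\Ad)$ is open.
\item[\textbf{b)}] If $K_X^2\geq1$, and $X$ is not a Del Pezzo surface of degree 1 with Picard rank 1 over $k$, then $X$ is admissible.
\end{itemize}
\end{theorem}

\begin{proof}
Let $X\to Y$ be a birational morphism as in the definition of admissible surfaces.
Then $Y(k)$ is Zariski dense, and $Y$ is mobile by Proposition~\ref{prp:dp} or Proposition~\ref{prp:cb}.
Assertion a) now follows from Theorem~\ref{thm:criterion} and Proposition~\ref{prp:blowup}.

By \cite{isk1}, a rational surface $X$ has a birational morphism onto a surface $Y$
that is either a Del Pezzo surface of Picard rank 1 or a conic bundle over a curve of genus 0.
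In our situation this curve has a rational point, so it is $\bP^1$.
Moreover $K_Y^2\geq K_X^2$, with equality only if $X\cong Y$.
Under the assumptions of b), the surface $Y$ is therefore a Del Pezzo surface of degree at least 2
or a conic bundle with $8-K_Y^2\leq7$ singular fibres.
\end{proof}

The density assumption is usually easy to check.
It follows from the existence of a single rational point if $Y$ is a Del Pezzo surface of degree at least 3 (see \cite{man} and \cite{kol2}),
or a conic bundle with at most 7 singular fibres \cite{km}.
If $Y$ is a Del Pezzo surface of degree 2, then a single rational point as in \cite{stv} suffices.
The special points that are excluded in \cite{stv} are the subject of the recent preprints \cite{gao} and \cite{ram}, which we do not use.

\section{Applications}

We start with problems 1 and 3.

\begin{theorem}
\label{thm:mazur}
\textbf{(Mazur's conjecture and weak weak approximation)}

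Let $X$ be an admissible surface, or a quartic double space of any dimension, over a number field $k$.
Suppose that $X(k)$ is Zariski dense.
\begin{itemize}
\item[\textbf{a)}] For every finite set $S$ of places, the closure of $X(k)$ in $\prod_{v\in S}X(k_v)$ is open.
\item[\textbf{b)}] If $k=\bQ$, then $X(\bQ)$ is dense in every connected component of $X(\bR)$ that contains a rational point.
\item[\textbf{c)}] The variety $X$ has weak weak approximation, and $X(k)$ is not thin.
\end{itemize}
\end{theorem}

\begin{proof}
The set $Z(X)$ is open, by Theorem~\ref{thm:main} or by Proposition~\ref{prp:dp} and Theorem~\ref{thm:criterion}.
It is also compact, so the closure in a) is its image under a projection. This image is open.
A subset of $X(\bR)$ that is open and closed is a union of connected components, which gives b).

Since $Z(X)$ is open and not empty, it contains a nonempty set of the form
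$\prod_{v\in S}N_v\times\prod_{v\notin S}X(k_v)$ with $S$ finite.
This implies weak weak approximation.
By a theorem of Colliot-Th\'el\`ene and Ekedahl (section 3.5 in \cite{ser2}), it follows that $X(k)$ is not thin.
\end{proof}

\begin{example}
\label{exm:spheres}
\textbf{(4 spheres)}

Let $X$ be the surface from the introduction.
The critical values of $1-2(x^2-1)^2-2(y^2-1)^2$ are $1$, $-1$ and $-3$,
and the branch quartic meets the line $z=0$ in 4 distinct points. So $X$ is smooth.
The region $2(x^2-1)^2+2(y^2-1)^2\leq1$ consists of 4 discs, one in each open quadrant.
Hence $X(\bR)$ consists of 4 spheres.

Let $P$ be the point with $x=y=z=w=1$. It does not lie on the ramification curve.
With $x=z+a$ and $y=z+b$ the equation becomes
\[
w^2=z^4-8(a^2+b^2)z^2-8(a^3+b^3)z-2(a^4+b^4).
\]
An exceptional curve through $P$ lies over a line with fixed $(a:b)$ on which the right hand side is a square.
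This forces $a^3+b^3=0$, so $P$ lies on at most 3 exceptional curves.
Thus $X(\bQ)$ is Zariski dense by \cite{stv}.
Each sphere has a rational point, and Theorem~\ref{thm:mazur} shows that $X(\bQ)$ is dense in $X(\bR)$.
\end{example}

We turn to problem 4.
A \textit{rational elliptic surface} is a smooth projective rational surface $J$
with a relatively minimal elliptic fibration $f:J\to\bP^1$ that has a section over $k$.

\begin{theorem}
\label{thm:rank}
\textbf{(fibres of positive rank)}

Let $J$ be a rational elliptic surface over a number field $k$, with at least 1 reducible geometric fibre.
Let $R\subset\bP^1(k)$ be the set of points whose fibre is an elliptic curve of positive rank.

Then $R$ is either finite or dense in $\prod_v\bP^1(k_v)$.
In particular, if $k=\bQ$, then $R$ is either finite or dense in $\bP^1(\bR)$.
\end{theorem}

\begin{proof}
Suppose that $R$ is infinite. Then $J(k)$ is Zariski dense.

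\claim{1} The set $Z(J)$ is open.

The zero section is a $(-1)$-curve. Its contraction is a surface $X$ with $K_X^2=1$.
A reducible fibre has a component that does not meet the zero section, and this component gives a $(-2)$-curve on $X$.
So $X$ is not a Del Pezzo surface.
By Theorem~\ref{thm:main}.b) it is admissible. Hence $J$ is admissible as well, and Theorem~\ref{thm:main}.a) applies.

\claim{2} The set $R$ meets every nonempty open subset $N\subset\prod_v\bP^1(k_v)$.

By Merel's theorem \cite{mer} there is an integer $m\geq1$ that annihilates the $k$-rational torsion of all elliptic curves over $k$.
Let $U\subset J$ be the dense open set of points that lie on a smooth fibre and are not $m$-torsion.

The set $N$ contains a rational point, and the zero section lifts it to $Z(J)$.
So $Z(J)\cap f^{-1}(N)$ is not empty, and it is open in $J(\Ad)$ by claim 1.
It remains open and nonempty if we require the coordinate at one fixed place to lie in $U$.
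Therefore it contains a point of $U(k)$.
This point has infinite order on its fibre, so its image lies in $R\cap N$.
\end{proof}

\begin{example}
\textbf{(Weierstrass families)}

Consider a family $y^2=x^3+A(t)x+B(t)$ with nonconstant $j$-invariant, where $\deg A\leq3$ and $\deg B\leq4$.
It defines a rational elliptic surface.
As forms of degree 4 and 6, the coefficients vanish at $t=\infty$ to order at least 1 and 2.
So the Weierstrass model has a singular point over $t=\infty$, and the corresponding fibre is reducible.
Theorem~\ref{thm:rank} applies to every such family.
\end{example}

\section{Table}

\begin{tab}
\label{tab:summary}
\textbf{(minimal rational surfaces with Zariski dense rational points)}
\begin{itemize}
\item In the type column, DP stands for a Del Pezzo surface of Picard rank 1 and CB for a minimal conic bundle.
\item The next 2 columns list earlier results on problem 1 and on weak weak approximation.
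A dash means that we know of no result that covers the whole class.
\item The last column states whether $Z(X)$ is open by Theorem~\ref{thm:main}. If so, then both properties hold.
\end{itemize}
\begin{center}
\begin{tabular}{|c|c||c|c||c|}
\hline
type & $K^2$ & problem 1 & weak weak approximation & $Z(X)$ open \\\hline\hline
DP & $\geq5$ & rational over $k$ & rational over $k$ & yes \\\hline
DP & $4$ & \cite{ss} & \cite{ss} & yes \\\hline
DP & $3$ & \cite{maz}, \cite{sd} & \cite{sd} & yes \\\hline
DP & $2$ & -- & \cite{dsw} & yes \\\hline
DP & $1$ & -- & -- & not treated \\\hline\hline
CB & $\geq3$ & \cite{ss} & \cite{ss} & yes \\\hline
CB & $2$ & -- & general surfaces \cite{ds} & yes \\\hline
CB & $1$ & -- & general surfaces \cite{ds} & yes \\\hline
CB & $\leq0$ & -- & -- & not treated \\\hline
\end{tabular}
\end{center}
\end{tab}

\end{document}
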